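\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\io}{\int_\Om}
\newcommand{\Tm}{T_{\max}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{The critical mass of a viscous isothermal self-gravitating gas\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the isothermal Navier--Stokes--Poisson system
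\[
\left\{
\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\[4pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla\rho=\mu\Delta u+(\mu+\lambda)\nabla\dv u+\rho\nabla\Phi,
\qquad \Phi=-\frac1{2\pi}\log|\cdot|*\rho,
\end{array}
\right.
\]
in a bounded domain $\Om\subset\R^2$ with no-slip walls. Weak solutions are known to exist if gravity is dropped or if the pressure grows faster. Here we construct them for the system itself, for all data of finite energy, and identify the critical mass. If $\io\rho<8\pi$, they are global and approach the set of hydrostatic equilibria. If $\io\rho\ge8\pi$ and $\Om$ is star-shaped, every solution collapses: in finite or infinite time it gathers the mass $8\pi$ in arbitrarily small discs. The proof rests on an interaction Morawetz estimate, in which gravity is absorbed by means of the equi-integrability of the density.

\smallskip\noindent
{\bf Math Subject Classification (2020):} 35Q30, 76N10, 35Q85, 35B44, 35B40
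\end{abstract}

\section{Introduction}

A long filament of viscous isothermal gas, moving under its own gravity and uniform along its axis, is described by
\begin{equation}\label{sys}
\left\{
\begin{array}{ll}
\rho_t+\dv(\rho u)=0, & (x,t)\in\Om\times(0,T),\\[4pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla\rho=\mu\Delta u+(\mu+\lambda)\nabla\dv u+\rho\nabla\Phi, & (x,t)\in\Om\times(0,T),\\[4pt]
\Phi(x,t)=-\frac1{2\pi}\io\log|x-y|\,\rho(y,t)\,dy, & (x,t)\in\R^2\times(0,T),\\[4pt]
u=0, & (x,t)\in\partial\Om\times(0,T),\\[4pt]
\rho(x,0)=\rho_0(x),\quad (\rho u)(x,0)=m_0(x), & x\in\Om.
\end{array}
\right.
\end{equation}
The cross-section $\Om\subset\R^2$ is a bounded domain, $\rho\ge0$ is the density, $u$ the velocity and $m=\rho u$ the momentum. The viscosities are constants with $\mu>0$ and $2\mu+\lambda>0$. The mass $M=\io\rho$ is conserved.

In two dimensions the isothermal pressure and gravity scale in the same way, so their competition should be decided by $M$ alone. Stod\'o\l kiewicz \cite{Sto} and Ostriker \cite{Ost} computed the equilibria of such filaments and found the critical value $2c^2/G_N$, where $c$ is the sound speed and $G_N$ the gravitational constant. In the units of \eqref{sys} this is $8\pi$. The rule that lighter filaments settle while heavier ones collapse is basic in the theory of star formation, see e.g.\ \cite{IM}. For the overdamped relative of \eqref{sys}, the Keller--Segel system, the role of $8\pi$ is well understood \cite{BDP}. For the fluid equations only conditional statements seem to be available. Chae \cite{Chae} excluded global weak solutions in the whole space under additional assumptions. For an inviscid model, Chen, Huang and Liu \cite{CHL} proved a priori bounds when $M\le8\pi$ and a blow-up criterion when $M>8\pi$, for solutions whose existence is assumed.

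Indeed, existence is the first obstacle. The theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} covers planar flows with pressure $\rho^\gamma$, $\gamma>1$. Its extensions to self-gravitating gases also need a superlinear pressure, see \cite{DFPS}, and \cite{ZT} for the planar case with pressure $\rho\log^d\rho$, $d>1$. For the linear pressure, the energy bounds $\rho|u|^2$ in $L^1$ but does not prevent it from concentrating. In the absence of gravity this difficulty was overcome by Plotnikov and Weigant \cite{PW}. We recall a special case of their theorem for comparison; it will not be used below.

\begin{proposition}\label{prop:PW}
Let $\partial\Om$ be smooth, $\mu+\lambda\ge0$, $0<\rho_0\in C^\infty(\overline\Om)$ and $m_0\in C_0^\infty(\Om;\R^2)$. If $\nabla\Phi$ in \eqref{sys} is replaced by a given bounded force, then the resulting problem has a weak solution on every finite time interval.
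\end{proposition}

Finite energy solutions of the same problem are studied in the recent preprint \cite{Yu}. Self-gravity is not a perturbation of this situation. The force $\nabla\Phi$ is not bounded by the energy, and $\rho\nabla\Phi$ is of the same order as the pressure gradient, from which the extra compactness has to be drawn. To our knowledge, the existence of global solutions of \eqref{sys} for large data has remained open for every value of $M$.

To state the results, we put
\begin{gather*}
H(\rho):=\io\rho\log^+\rho,\qquad N(\rho,m):=H(\rho)+\io\frac{|m|^2}{\rho},\qquad Q(\rho,r):=\sup_{x\in\R^2}\int_{B_r(x)\cap\Om}\rho,\\
W(\rho):=\frac1{4\pi}\io\io\rho(x)\rho(y)\log\frac1{|x-y|},\qquad
E(\rho,m):=\frac12\io\frac{|m|^2}\rho+\io\rho\log\rho-W(\rho).
\end{gather*}
Where $\rho=0$, the quotient $|m|^2/\rho$ is read as $0$ if $m=0$ and as $\infty$ otherwise. The data $(\rho_0,m_0)$ are called \emph{admissible} if $\rho_0\ge0$, $M=\io\rho_0>0$ and $N(\rho_0,m_0)<\infty$. Thus vacuum is allowed.

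Weak solutions, which always satisfy the energy inequality, are introduced in Definition \ref{def:weak}. A weak solution on $[0,\Tm)$ is called \emph{maximal} if $\Tm=\infty$ or $\limsup_{t\to\Tm}N(\rho(t),m(t))=\infty$. An \emph{equilibrium} is a bounded density with $\rho=ce^\Phi$ in $\Om$ for some $c>0$, where $\Phi$ is its potential.

\begin{thm}\label{thm:main}
Let $\Om\subset\R^2$ be a bounded domain and let $(\rho_0,m_0)$ be admissible. Then \eqref{sys} has a maximal weak solution. If
\[
M<8\pi,
\]
then every maximal weak solution is global and satisfies $\sup_{t\ge0}N(\rho(t),m(t))<\infty$. In this case every sequence $t_n\to\infty$ has a subsequence along which $(\rho(t_n),m(t_n))\rightharpoonup(\rho_\infty,0)$ in $L^1(\Om)$, where $\rho_\infty$ is an equilibrium of mass $M$.
\end{thm}

No regularity of $\partial\Om$, no symmetry and no smallness of the velocity is required. In a disc the limit is the profile of \cite{Sto,Ost}.

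\begin{cor}\label{cor:disc}
Let $\Om=B_L(0)$ and $M<8\pi$. Then every global weak solution satisfies
\[
\rho(t)\rightharpoonup\frac{8b}{(1+b|x|^2)^2}\quad\text{in }L^1(\Om)\text{ as }t\to\infty,\qquad\text{where } b=\frac{M}{(8\pi-M)L^2}.
\]
\end{cor}

The second theorem describes what happens at and above the threshold.

\begin{thm}\label{thm:collapse}
Let $\Om\subset\R^2$ be a bounded domain, and consider any maximal weak solution of \eqref{sys}.
\begin{itemize}
\item[(i)] If $\Tm<\infty$, then for each $q\in(0,8\pi)$ there is $A>0$ such that
\[
Q\Big(\rho(t),\,A(\Tm-t)\sqrt{|\log(\Tm-t)|}\Big)>q\qquad\text{for all $t$ close to }\Tm.
\]
\item[(ii)] If $\Om$ is star-shaped and $M\ge8\pi$, then, whether or not $\Tm$ is finite,
\[
\liminf_{t\to\Tm}Q(\rho(t),r)\ge8\pi\quad\text{for all }r>0,\qquad\text{and}\qquad \lim_{t\to\Tm}H(\rho(t))=\infty.
\]
\item[(iii)] If $\Om$ is convex, $M>8\pi$ and $\Tm=\infty$, then there is $c>0$ such that $\sup_{s\le t}H(\rho(s))\ge c\log t$ for all large $t$.
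\end{itemize}
\end{thm}

Together the two theorems give a dichotomy that depends neither on the initial velocity nor on the viscosities.

\begin{cor}
Let $\Om$ be star-shaped and let $(\rho_0,m_0)$ be admissible. Then \eqref{sys} has a global weak solution with $\sup_{t\ge0}H(\rho(t))<\infty$ if and only if $M<8\pi$.
\end{cor}

We do not decide for which data the collapse in Theorem \ref{thm:collapse}\,(ii) takes finite time. Nor do we claim that weak solutions are unique or renormalized.

The main step is a local bound for $\rho$ in $L^2_tH^{-1/2}_x$. That such a bound restores compactness is an idea of \cite{PW}, where it is derived from the Radon transform. We obtain it from an interaction Morawetz functional, a tool developed for Schr\"odinger equations \cite{CGT,PV} and carried over to fluid and kinetic models in \cite{AMZ,Moini}. Gravity adds to this computation a three-body term of the same order as the coercive one. We show that its coefficient is the mass in small discs, so that it can be absorbed. This use of equi-integrability to make the constant of a critical estimate small is known from drift-diffusion systems, see \cite{BHN,Cao}.

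\section{Inequalities for densities of finite entropy}\label{sec:ineq}

All functions on $\Om$ are extended by zero, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$. We write $\eta_\ep$ for a standard radial mollifier supported in $B_\ep(0)$. In this section $\rho\ge0$ has mass $M$ and $H(\rho)<\infty$. Splitting at the level $k>1$ gives, for measurable $A\subset\Om$ and $r\in(0,1)$,
\begin{equation}\label{equi}
\int_A\rho\le k|A|+\frac{H(\rho)}{\log k},\qquad\text{in particular}\qquad Q(\rho,r)\le\pi r+\frac{H(\rho)}{\log(1/r)}.
\end{equation}
We also use Young's inequality in the form
\begin{equation}\label{young}
st\le s\log^+s+e^t\qquad\text{for }s,t\ge0.
\end{equation}
Let $\Om':=\Om+B_1(0)$. Trudinger's inequality states that $\int_{\Om'}\exp(|w|^2/\|\nabla w\|_2^2)\le C$ for $0\ne w\in H^1_0(\Om')$. Together with \eqref{young} it yields
\begin{equation}\label{trud}
\io\rho|w|^2\le C(1+H(\rho))\|\nabla w\|_2^2\qquad\text{for all }w\in H^1_0(\Om').
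\end{equation}

The number $8\pi$ enters through the following localized form of the logarithmic Hardy--Littlewood--Sobolev inequality, cf.\ \cite{CL}.

\begin{lem}\label{lem:log}
For $\alpha\in(0,2)$ and $r>0$,
\begin{equation}\label{loghls}
\alpha\io\io\rho(x)\rho(y)\log^+\frac r{|x-y|}\le Q(\rho,r)H(\rho)+\frac{2\pi r^2M}{2-\alpha}.
\end{equation}
Moreover, for each $q\in(0,8\pi)$ there are $c_1,c_2>0$, depending only on $q$, $M$ and $\Om$, such that
\begin{equation}\label{coerc}
E(\rho,m)\ge c_1N(\rho,m)-c_2\log\tfrac1r\qquad\text{whenever }r\in(0,\tfrac12]\text{ and }Q(\rho,r)\le q.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{young}, for every $x$,
\[
\alpha\int_{B_r(x)}\rho(y)\log\frac r{|x-y|}\,dy\le\int_{B_r(x)}\rho\log^+\rho+\frac{2\pi r^2}{2-\alpha}.
\]
Multiplying by $\rho(x)$ and applying Fubini's theorem gives \eqref{loghls}. Next we have
\begin{equation}\label{split}
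\log\frac1{|z|}=\log^+\frac r{|z|}+\min\Big\{\log\frac1{|z|},\log\frac1r\Big\}.
\end{equation}
Choose $\alpha\in(\frac q{4\pi},2)$. Then $W(\rho)\le\theta H(\rho)+C\log\frac1r$ with $\theta:=\frac q{4\pi\alpha}<1$. Since $\io\rho\log\rho\ge H(\rho)-|\Om|$, this implies \eqref{coerc}.
\end{proof}

\begin{lem}\label{lem:weak}
Suppose that $(\rho_n,m_n)\rightharpoonup(\rho,m)$ in $L^1(\Om)$ and that $N(\rho_n,m_n)$ is bounded. Then
\[
\io\io k(x,y)\rho_n(x)\rho_n(y)\to\io\io k(x,y)\rho(x)\rho(y)\qquad\text{for all }k\in L^\infty(\Om\times\Om),
\]
and $W(\rho_n)\to W(\rho)$. The functionals $N$ and $E$ are lower semicontinuous along the sequence.
\end{lem}

\begin{proof}
The functions $x\mapsto\io k(x,y)\rho_n(y)\,dy$ are uniformly bounded and converge a.e. Hence Egorov's theorem and \eqref{equi} give the first claim. It applies to the second kernel in \eqref{split}. By \eqref{loghls} and \eqref{equi}, the contribution of the first kernel tends to zero as $r\to0$, uniformly in $n$. Thus $W(\rho_n)\to W(\rho)$. The remaining terms of $N$ and $E$ have convex, lower semicontinuous integrands.
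\end{proof}

The constant in \eqref{trud} does not become small when $w$ lives at small scales, and this is why the energy does not exclude concentration. To do better we introduce, for $\ell\in(0,1]$ and $0\le\sigma\in L^1(\Om)$,
\[
\psi_\ell(z):=\sqrt{\ell^2+|z|^2},\qquad R_\ell(\sigma):=\io\io\frac{\sigma(x)\sigma(y)}{\psi_\ell(x-y)}.
\]

\begin{lem}\label{lem:interp}
There is $C>0$ such that for all $\ell,\ep\in(0,1]$ and $v\in H^1_0(\Om;\R^2)$,
\begin{gather}
\|\psi_\ell^{-3/2}*\sigma\|_2^2\le CR_\ell(\sigma),\label{kernel}\\
\io\sigma\,|\eta_\ell*(v-\eta_\ep*v)|^2\le C\ep^{1/2}R_\ell(\sigma)^{1/2}\|\nabla v\|_2^2.\label{interp}
\end{gather}
\end{lem}

\begin{proof}
In $\R^2$ we have $|z|^{-3/2}*|z|^{-3/2}=c|z|^{-1}$ and $\|\psi_\ell^{-3/2}\|_2^2=2\pi/\ell$. Therefore
\[
\psi_\ell^{-3/2}*\psi_\ell^{-3/2}\le C\min\{|z|^{-1},\ell^{-1}\}\le C\psi_\ell^{-1},
\]
which proves \eqref{kernel}. Also $|z|^{-3/2}*\eta_\ell\le C\psi_\ell^{-3/2}$. Convolution with $|z|^{-3/2}$ maps $L^2$ into $L^4$ by the Hardy--Littlewood--Sobolev inequality, so
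\[
\big\||z|^{-1}*\eta_\ell*\sigma\big\|_4\le C\|\psi_\ell^{-3/2}*\sigma\|_2\le CR_\ell(\sigma)^{1/2}.
\]
Let $w:=v-\eta_\ep*v$ and $\phi:=|w|^2$. Then $|\eta_\ell*w|^2\le\eta_\ell*\phi$ and $\phi\le\frac1{2\pi}|z|^{-1}*|\nabla\phi|$. Consequently
\[
\io\sigma|\eta_\ell*w|^2\le C\|\nabla\phi\|_{4/3}\,\big\||z|^{-1}*\eta_\ell*\sigma\big\|_4\le C\|w\|_4\|\nabla w\|_2R_\ell(\sigma)^{1/2}.
\]
Finally $\|\nabla w\|_2\le2\|\nabla v\|_2$ and $\|w\|_2\le\ep\|\nabla v\|_2$. Ladyzhenskaya's inequality gives $\|w\|_4\le C\ep^{1/2}\|\nabla v\|_2$, and \eqref{interp} follows.
\end{proof}

As is customary for logarithmic kernels (see e.g.\ \cite{SS}), we write the gravitational force in symmetrized form. For a Lipschitz vector field $\xi$ let
\[
G(\rho,\xi):=-\frac1{4\pi}\io\io\rho(x)\rho(y)\,\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.
\]
This equals $\io\rho\nabla\Phi\cdot\xi$ whenever $\rho\,(|z|^{-1}*\rho)$ is integrable on the support of $\xi$. The next lemma is the three-body estimate mentioned in the introduction.

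\begin{lem}\label{lem:three}
Let $\zeta\in C_0^\infty(\Om)$ with $0\le\zeta\le1$, and put $\sigma:=\zeta\rho$, $V:=\nabla\psi_\ell*\sigma$ and $\xi:=\zeta V$. Then for all $r>0$,
\[
|G(\rho,\xi)|\le\frac{Q(\rho,r)}{2\pi}\,R_\ell(\sigma)+M^3\Big(\frac1r+\|\nabla\zeta\|_\infty\Big).
\]
\end{lem}

\begin{proof}
Nonzero vectors $A,B\in\R^3$ satisfy $\big|\frac A{|A|}-\frac B{|B|}\big|\le\min\{2,\frac{2|A-B|}{|A|}\}$. We apply this to $A=(x-z,\ell)$ and $B=(y-z,\ell)$ and obtain
\[
\frac{|V(x)-V(y)|}{|x-y|}\le\io\frac{2\sigma(z)\,dz}{\max\{|x-y|,\psi_\ell(x-z)\}}.
\]
Since $|V|\le M$ and $\xi(x)-\xi(y)=\zeta(x)(V(x)-V(y))+(\zeta(x)-\zeta(y))V(y)$, it follows that
\[
|G(\rho,\xi)|\le\frac1{2\pi}\io\io\io\frac{\sigma(x)\rho(y)\sigma(z)}{\max\{|x-y|,\psi_\ell(x-z)\}}+\frac{M^3}{4\pi}\|\nabla\zeta\|_\infty.
\]
The part of the triple integral with $|x-y|<r$ is at most $Q(\rho,r)R_\ell(\sigma)$. The rest is at most $M^3/r$.
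\end{proof}

\begin{remark}
By \eqref{equi}, the factor in front of $R_\ell(\sigma)$ can be made arbitrarily small, uniformly on every family with bounded $H$. No restriction on $M$ is involved.
\end{remark}

\section{Preliminaries for the Navier--Stokes--Poisson model}\label{sec:pre}

We treat \eqref{sys} together with a regularization by a fourth-order viscosity. For $\delta\in[0,1]$ let
\[
a_\delta(u,\xi):=\io\Big(\mu\nabla u:\nabla\xi+(\mu+\lambda)\dv u\,\dv\xi+\delta D^2u:D^2\xi\Big).
\]
The velocity space is $Y_0:=H^1_0(\Om;\R^2)$ for $\delta=0$, and $Y_\delta:=H^2_0(\Om;\R^2)$ for $\delta>0$. On $Y_\delta$ we have
\[
a_\delta(u,u)\ge\nu\|\nabla u\|_2^2+\delta\|D^2u\|_2^2,\qquad \nu:=\min\{\mu,2\mu+\lambda\}>0.
\]
Along a solution we abbreviate $N(t):=N(\rho(t),m(t))$ and $E(t):=E(\rho(t),m(t))$.

\begin{dfn}\label{def:weak}
Let $\tau,K>0$. The class $\cS_\delta(\tau,K)$ consists of all triples $(\rho,m,u)$ with the following properties. The functions $\rho\ge0$ and $m$ are weakly continuous from $[0,\tau]$ into $L^1(\Om)$, and $\io\rho(0)=M$. Moreover $u\in L^2(0,\tau;Y_\delta)$, $m=\rho u$ a.e., and
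\[
\sup_{t\in[0,\tau]}N(t)\le K,\qquad\int_0^\tau a_\delta(u,u)\le K.
\]
For all $t\in[0,\tau]$, $\phi\in C^1(\R^2)$ and $\xi\in C_0^\infty(\Om;\R^2)$,
\begin{align}
\io\rho(t)\phi-\io\rho(0)\phi&=\int_0^t\io m\cdot\nabla\phi,\label{cont}\\
\io m(t)\cdot\xi-\io m(0)\cdot\xi&=\int_0^t\Big\{\io\big(m\otimes u:\nabla\xi+\rho\dv\xi\big)+G(\rho,\xi)-a_\delta(u,\xi)\Big\}.\label{mom}
\end{align}
A \emph{weak solution} of \eqref{sys} on $[0,T)$ is a triple with $(\rho,m)(0)=(\rho_0,m_0)$ which, for each $\tau<T$, belongs to $\cS_0(\tau,K)$ for some $K$, and which satisfies, with $\delta=0$,
\begin{equation}\label{energy}
E(t)+\int_0^ta_\delta(u,u)\le E(0)\qquad\text{for all }t\in[0,T).
\end{equation}
\end{dfn}

Taking $\phi=1$ shows that the mass is conserved. The first lemma says that the mass $8\pi$ needs a definite time to assemble in a small disc.

\begin{lem}\label{lem:time}
Let $q\in(0,8\pi)$ and $E_*\in\R$. There are $c_3,c_4>0$, depending only on $q$, $E_*$, $M$ and $\Om$, with the following property. Suppose that $(\rho,m)$ satisfies \eqref{cont} on $[0,T)$, that $N$ is locally bounded and that $E\le E_*$ there. If $r\in(0,\frac12]$ and $Q(\rho(s),2r)\le q$ for some $s\in[0,T)$, then
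\[
N(t)+|E(t)|\le c_4\log\frac1r\qquad\text{for all }t\in[s,T)\text{ with }t-s\le\frac{c_3r}{\sqrt{\log(1/r)}}.
\]
\end{lem}

\begin{proof}
Let $q':=\frac12(q+8\pi)$. For $x\in\R^2$ choose $\phi_x\in C^1(\R^2)$ with $1_{B_r(x)}\le\phi_x\le1_{B_{2r}(x)}$ and $|\nabla\phi_x|\le2/r$, and set $y(t):=\sup_x\io\rho(t)\phi_x$. Then $y(s)\le q$ and $Q(\rho(t),r)\le y(t)$. By \eqref{cont} and $\|m\|_1\le\sqrt{MN}$, the function $y$ is locally Lipschitz with $|y'|\le\frac2r\sqrt{MN}$.

As long as $y\le q'$, the estimate \eqref{coerc} with $q'$ in place of $q$, together with $E\le E_*$, gives $N+|E|\le c_4\log\frac1r$. During this time
\[
y(t)\le q+\frac2r\sqrt{Mc_4\log(1/r)}\,(t-s).
\]
With $c_3:=(q'-q)/(4\sqrt{Mc_4})$, the value $q'$ is therefore not reached in the stated interval.
\end{proof}

Since the pressure is linear, we shall never need strong convergence of densities. The next lemma isolates what is needed instead. We fix finite-dimensional spaces $X_1\subset X_2\subset\dots\subset C_0^\infty(\Om;\R^2)$ whose union is dense in $C_0^\infty(\Om;\R^2)$ for the $C^2$ norm.

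\begin{lem}\label{lem:limit}
Let $\delta_n\to\delta$ in $[0,1]$. Let $(\rho_n,m_n,u_n)$ have all properties of the class $\cS_{\delta_n}(\tau,K)$, except that \eqref{mom} is only required for $\xi\in X_n$. Assume that for every nonnegative $\zeta\in C_0^\infty(\Om)$,
\begin{equation}\label{noconc}
\lim_{\ep\to0}\limsup_{n\to\infty}\int_0^\tau\io\zeta\,(\rho_n+|m_n|)\,|u_n-\eta_\ep*u_n|=0.
\end{equation}
Then there is $(\rho,m,u)\in\cS_\delta(\tau,K)$ such that, along a subsequence, $u_n\rightharpoonup u$ in $L^2(0,\tau;Y_\delta)$ and $(\rho_n(t),m_n(t))\rightharpoonup(\rho(t),m(t))$ in $L^1(\Om)$ for all $t\in[0,\tau]$. Moreover, for all $t\in[0,\tau]$,
\begin{equation}\label{lsc}
E(\rho(t),m(t))+\int_0^ta_\delta(u,u)\le\liminf_{n\to\infty}\Big(E(\rho_n(t),m_n(t))+\int_0^ta_{\delta_n}(u_n,u_n)\Big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{equi} and $\int_A|m_n|\le(K\int_A\rho_n)^{1/2}$, the functions $\rho_n(t)$ and $m_n(t)$ are equi-integrable, uniformly in $n$ and $t$. By \eqref{cont} and \eqref{mom}, their integrals against $\phi\in C^1(\R^2)$ and $\xi\in\bigcup_kX_k$, respectively, are equicontinuous in $t$. Every bounded function on $\Om$ is a limit in measure of a bounded sequence of such test functions, so the same holds for integrals against bounded functions.

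The theorems of Dunford--Pettis and Arzel\`a--Ascoli now give a subsequence with the stated convergences and with weakly continuous limits $\rho$ and $m$. The bounds by $K$, as well as \eqref{lsc}, follow from Lemma \ref{lem:weak} and weak lower semicontinuity.

Let $f_n$ stand for $\rho_n$ or for a component of $m_n$, and let $f$ be its limit. For $\phi\in C_0^\infty(\Om)$ and $t\le\tau$ we claim that
\begin{equation}\label{prod}
\int_0^t\io\phi f_nu_n\to\int_0^t\io\phi fu.
\end{equation}
For fixed $\ep$, the functions $\eta_\ep*(\phi f_n)$ converge to $\eta_\ep*(\phi f)$ pointwise and boundedly, hence in $L^2(\Om\times(0,\tau))$. Therefore \eqref{prod} holds with $\eta_\ep*u_n$ and $\eta_\ep*u$ in place of $u_n$ and $u$. As $\ep\to0$, the error on the left is controlled by \eqref{noconc}. The error on the right is controlled by \eqref{trud}:
\[
\int_0^\tau\io(\rho+|m|)|u-\eta_\ep*u|\le C\int_0^\tau\Big(\io\rho|u-\eta_\ep*u|^2\Big)^{1/2}\le C\int_0^\tau\|\nabla(u-\eta_\ep*u)\|_2\to0.
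\]
This proves \eqref{prod}. It shows that $m=\rho u$ and that the convective term in \eqref{mom} converges.

The term $G(\rho_n,\xi)$ converges by Lemma \ref{lem:weak} and dominated convergence. All other terms are linear; when $\delta=0$, note that $\delta_n\int_0^\tau\|D^2u_n\|_2\le\sqrt{\delta_n\tau K}\to0$. Thus \eqref{cont} holds, and \eqref{mom} holds for $\xi\in\bigcup_kX_k$. By density it holds for all $\xi\in C_0^\infty(\Om;\R^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In view of Lemma \ref{lem:limit}, the task is to verify \eqref{noconc} uniformly in the regularization. The following interaction estimate is the heart of the proof.

\begin{lem}\label{lem:mor}
Let $\tau,K>0$ and let $\zeta\in C_0^\infty(\Om)$ with $0\le\zeta\le1$. There is $C>0$ such that for all $\delta\in[0,1]$, all $\ell\in(0,1]$ with $\ell\ge\delta$, and all $(\rho,m,u)\in\cS_\delta(\tau,K)$,
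\[
\int_0^\tau R_\ell(\zeta\rho(t))\,dt\le C.
\]
\end{lem}

\begin{proof}
Write $\psi=\psi_\ell$, $\sigma=\zeta\rho$, $R=R_\ell(\sigma)$, $V=\nabla\psi*\sigma$ and $\xi=\zeta V$. Constants below do not depend on $\delta$ or $\ell$. We have $|\nabla\psi|\le1$, $D^2\psi\ge0$ and $\Delta\psi\ge1/\psi$. By \eqref{cont},
\[
V_t=-D^2\psi*(\zeta m)+\nabla\psi*(m\cdot\nabla\zeta).
\]
As $m$ is weakly continuous, $\xi$ belongs to $C^1([0,\tau];C^2)$, and it takes values in $C_0^\infty(\Om;\R^2)$. Approximating by Riemann sums in time, we may therefore use it in \eqref{mom}. Since $|\io m\cdot\xi|\le M\sqrt{MK}$, this gives
\begin{equation}\label{mor1}
\int_0^\tau\Big\{\io\big(m\cdot\xi_t+m\otimes u:\nabla\xi\big)+\io\rho\dv\xi+G(\rho,\xi)-a_\delta(u,\xi)\Big\}\le C.
\end{equation}
We estimate the four terms for a.e.\ $t$.

In the first one, the contributions containing $\nabla\zeta$ are bounded by $\|\nabla\zeta\|_\infty(\|m\|_1^2+M\io\rho|u|^2)\le C$. Since $D^2\psi$ is even, the remaining contributions add up to
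\begin{align*}
&\io\io\sigma(x)\sigma(y)\,u(x)\cdot D^2\psi(x-y)\,(u(x)-u(y))\\
&\qquad=\frac12\io\io\sigma(x)\sigma(y)\,(u(x)-u(y))\cdot D^2\psi(x-y)\,(u(x)-u(y))\ge0.
\end{align*}
The pressure term satisfies
\[
\io\rho\dv\xi=\io\io\sigma(x)\sigma(y)\Delta\psi(x-y)+\io\rho V\cdot\nabla\zeta\ge R-C.
\]
By \eqref{equi} we can fix $r>0$, depending only on $K$, such that $Q(\rho(t),r)\le\pi/2$ for all $t$. Then Lemma \ref{lem:three} gives
\[
G(\rho,\xi)\ge-\tfrac14R-C.
\]
For the viscous term we use $\ell\le\psi\le1+\diam\Om$ on $\Om-\Om$. On this set
\[
|D^2\psi|\le C\psi^{-1}\le C\psi^{-3/2},\qquad|D^3\psi|\le C\psi^{-2}\le C\ell^{-1/2}\psi^{-3/2}.
\]
Hence \eqref{kernel} yields $\|\nabla\xi\|_2+\ell^{1/2}\|D^2\xi\|_2\le C(1+R^{1/2})$. Since $\delta\le\ell$, we obtain
\[
|a_\delta(u,\xi)|\le C\,a_\delta(u,u)^{1/2}(1+R^{1/2})\le\tfrac14R+C\big(1+a_\delta(u,u)\big).
\]
Inserting these estimates in \eqref{mor1} gives $\frac12\int_0^\tau R\le C$.
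\end{proof}

\begin{remark}\label{rem:force}
If $\delta=0$, we may let $\ell\to0$. Choosing $\zeta=1$ near a given compact set, we see that $\rho\,(|z|^{-1}*\rho)$ is locally integrable in $\Om\times[0,\tau]$. So for every weak solution $\rho\nabla\Phi$ is a locally integrable function, and \eqref{sys} holds in the usual sense of distributions.
\end{remark}

\begin{lem}\label{lem:compact}
If $\delta_n\in[0,1]$, $\delta_n\to0$ and $(\rho_n,m_n,u_n)\in\cS_{\delta_n}(\tau,K)$, then the conclusions of Lemma \ref{lem:limit} hold with $\delta=0$.
\end{lem}

\begin{proof}
Let $(\rho,m,u)\in\cS_\delta(\tau,K)$, let $\zeta\in C_0^\infty(\Om)$ with $0\le\zeta\le1$, and put $w:=u-\eta_\ep*u$. Suppose first that $\delta>0$. The embedding $H^2(\R^2)\subset C^{0,3/4}(\R^2)$ and Poincar\'e's inequality give $\|w-\eta_\delta*w\|_\infty\le C\delta^{3/4}\|D^2u\|_2$. Together with \eqref{interp} for $\ell=\delta$, this shows that
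\begin{align*}
\io\zeta(\rho+|m|)|w|&\le C\Big(\io\zeta\rho|w|^2\Big)^{1/2}\\
&\le C\ep^{1/4}R_\delta(\zeta\rho)^{1/4}\|\nabla u\|_2+C\delta^{3/4}\|D^2u\|_2.
\end{align*}
Integrating in time and using Lemma \ref{lem:mor}, we find
\[
\int_0^\tau\io\zeta(\rho+|m|)|u-\eta_\ep*u|\le C(\ep^{1/4}+\delta^{1/4}),
\]
where $C$ does not depend on $\ep$ or $\delta$. For $\delta=0$ the same bound follows from \eqref{interp}, Lemma \ref{lem:mor} and Fatou's lemma on letting $\ell\to0$. Thus \eqref{noconc} holds.
\end{proof}

This compactness yields local solutions for any mass.

\begin{lem}\label{lem:local}
For all $M>0$ and $j\in\mathbb N$ there is $\tau=\tau(M,j)>0$ with the following property. For all admissible data of mass $M$ with $N(\rho_0,m_0)\le j$ there is an element of some $\cS_0(\tau,K)$ which attains these data and satisfies \eqref{energy} on $[0,\tau]$.
\end{lem}

\begin{proof}
Theorem \ref{thm:galerkin} provides $\tau$, $K$ and, for each $\delta\in(0,1]$, an element of $\cS_\delta(\tau,K)$ which attains the data and satisfies \eqref{energy}. We let $\delta\to0$ and apply Lemma \ref{lem:compact} and \eqref{lsc}.
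\end{proof}

The same compactness governs the behavior for large times.

\begin{lem}\label{lem:omega}
Consider a global weak solution. Suppose that $t_n\to\infty$ and that $Q(\rho(t_n),2r)\le q$ for some $r\in(0,\frac12]$ and $q<8\pi$. Then, along a subsequence, $(\rho(t_n),m(t_n))\rightharpoonup(\rho_\infty,0)$ in $L^1(\Om)$, where $\rho_\infty$ is an equilibrium of mass $M$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:time} there is $\tau>0$ such that $N+|E|$ is bounded on $\bigcup_n[t_n,t_n+\tau]$. In particular $E(t_n)$ is bounded below, so \eqref{energy} gives $\int_0^\infty\|\nabla u\|_2^2<\infty$. The time shifts by $t_n$ thus belong to one class $\cS_0(\tau,K)$, and their velocities tend to zero.

By Lemma \ref{lem:compact}, a subsequence converges to an element of $\cS_0(\tau,K)$ with vanishing velocity. Its momentum vanishes for all $t\in[0,\tau]$ by weak continuity. By \eqref{cont}, its density $\rho_\infty$ does not depend on $t$.

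Let $\Phi$ be the potential of $\rho_\infty$. It is bounded in $\Om$ by \eqref{young}. From \eqref{mom} and Remark \ref{rem:force} we get $\nabla\rho_\infty=\rho_\infty\nabla\Phi\in L^1_{loc}(\Om)$. Hence $\rho_\infty\in W^{1,1}_{loc}(\Om)\subset L^2_{loc}(\Om)$, and so $\nabla\Phi\in L^p_{loc}(\Om)$ for all $p<\infty$. The product rule now gives $\nabla(\rho_\infty e^{-\Phi})=0$. Since $\Om$ is connected, $\rho_\infty=ce^\Phi$ with a constant $c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_0:=0$. If the solution has been constructed on $[0,t_k]$, then $(\rho(t_k),m(t_k))$ is admissible. Let $j_k$ be the least positive integer with $j_k\ge N(t_k)$. Lemma \ref{lem:local} continues the solution up to $t_{k+1}:=t_k+\tau(M,j_k)$. The relations \eqref{cont}--\eqref{energy} on consecutive intervals add up, so we obtain a weak solution on $[0,\Tm)$ with $\Tm:=\lim_kt_k$. If $\Tm<\infty$, then $\tau(M,j_k)\to0$, which forces $j_k\to\infty$. Hence the solution is maximal.

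If $M<8\pi$, then \eqref{coerc} applies with $q=M$ and $r=\frac12$ at all times. By \eqref{energy}, $N$ is then bounded along every weak solution, so maximal solutions are global. The last assertion follows from Lemma \ref{lem:omega} with $q=M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
By Theorem \ref{thm:main} it suffices to show that the stated profile is the only equilibrium of mass $M$. We use moving planes in integral form, as in \cite{CLO}. Let $\rho$ be an equilibrium. For $s\in(0,L)$ put
\[
x^s:=(2s-x_1,x_2),\qquad\Sigma_s:=\Om\cap\{x_1>s\},\qquad v_s(x):=\Phi(x)-\Phi(x^s).
\]
For $x\in\Sigma_s$ we have
\[
v_s(x)=\frac1{2\pi}\int_{\{y_1>s\}}\log\frac{|x^s-y|}{|x-y|}\,\big(\rho(y)-\rho(y^s)\big)\,dy,
\]
and the kernel is positive. If $y\in\Sigma_s$, then $y^s\in\Om$ and $\rho(y)-\rho(y^s)\le Cv_s^+(y)$. If $y\notin\Om$, then $\rho(y)-\rho(y^s)\le0$, with strict inequality on a set of positive measure. With $P_s:=\Sigma_s\cap\{v_s>0\}$ we deduce
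\[
v_s(x)<C\,\sup_{\Sigma_s}v_s^+\int_{P_s}\log\frac{2L}{|x-y|}\,dy\qquad\text{for }x\in\Sigma_s.
\]
Thus $P_s=\emptyset$ as soon as $|P_s|$ is below a fixed constant, which is the case for $s$ near $L$. Moreover, $P_s=\emptyset$ implies $v_s<0$ in $\Sigma_s$, and hence $|P_{s'}|\to0$ as $s'\to s$. So the set of $s\in(0,L)$ with $P_s=\emptyset$ is nonempty and open. It is also relatively closed, and therefore equals $(0,L)$.

Letting $s\to0$ and rotating the axes, we find that $\rho$ is radial. Then $w=\log\rho$ is a bounded radial solution of $-\Delta w=e^w$, and is determined by $w(0)$. Hence $\rho=8b(1+b|x|^2)^{-2}$ for some $b>0$, and the mass determines $b$.
\end{proof}

\section{Collapse}\label{sec:collapse}

The classical virial identity excludes heavy equilibria. We give a version that needs no regularity of the boundary.

\begin{lem}\label{lem:virial}
If $\Om$ is star-shaped, then every equilibrium has mass $M<8\pi$.
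\end{lem}

\begin{proof}
We may assume that $\Om$ is star-shaped with respect to the origin. Since $\rho$ is bounded, $f:=ce^\Phi$ is a positive function in $C^1(\R^2)$, and $f=\rho$ in $\Om$. Let $F(s):=\int_{s\Om}f=s^2\io f(sx)\,dx$. For $s\in[1,2]$ we have $\Om\subset s\Om\subset2\Om$, so
\[
F(s)-F(1)\ge(s^2-1)\,|\Om|\inf_{2\Om}f.
\]
Therefore
\[
0<F'(1)=2M+\io\rho\,x\cdot\nabla\Phi=2M+G(\rho,x)=2M-\frac{M^2}{4\pi}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
(i) Take $c_3$ from Lemma \ref{lem:time} with $E_*=E(0)$, and let
\[
r:=c_3^{-1}(\Tm-t)\sqrt{|\log(\Tm-t)|}.
\]
For $t$ close to $\Tm$ we have $\Tm-t\le r\le\frac12$, and hence $c_3r/\sqrt{\log(1/r)}\ge\Tm-t$. If $Q(\rho(t),2r)\le q$ held for such a $t$, then $N$ would be bounded on $[t,\Tm)$, contrary to maximality. So (i) holds with $A=2/c_3$.

(ii) If $\Tm<\infty$, the first claim follows from (i). If $\Tm=\infty$ and the claim fails, then Lemma \ref{lem:omega} produces an equilibrium of mass $M\ge8\pi$, contradicting Lemma \ref{lem:virial}. In both cases \eqref{equi} gives $\liminf_{t\to\Tm}H(\rho(t))\ge(8\pi-\pi r)\log\frac1r$ for every $r\in(0,1)$. This proves the second claim.

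(iii) Fix $t\ge1$ and put $H_*:=1+\sup_{s\le t}H(\rho(s))$. Constants below do not depend on $t$. By \eqref{loghls} with $\alpha=r=1$ we have $W(\rho(s))\le CH_*$ for $s\le t$. So \eqref{energy} and \eqref{trud} give
\begin{equation}\label{rate1}
\sup_{s\le t}N(s)+\int_0^t\|\nabla u\|_2^2\le CH_*,\qquad\int_0^t\io\rho|u|^2\le CH_*^2.
\end{equation}
We may assume that $0\in\Om$. The Minkowski functional $g$ of $\Om$ is Lipschitz, equals $1$ on $\partial\Om$ and satisfies $x\cdot\nabla g=g$ a.e. For $\ep\in(0,1]$ let
\[
h:=e^{(g-1)/\ep},\qquad\xi:=(1-h)x.
\]
This field vanishes on $\partial\Om$, and in $\Om$ it satisfies $|\xi|\le C$, $|\nabla\xi|\le C/\ep$ and $\dv\xi\le2-gh/\ep$. It is a uniform limit of fields in $C_0^\infty(\Om;\R^2)$ whose gradients converge boundedly a.e., so it can be used in \eqref{mom}.

For $x,y\in\Om$ we have
\[
\frac{|h(x)x-h(y)y|}{|x-y|}\le C\big(h(x)+h(y)\big)\min\Big\{\frac1\ep,\frac1{|x-y|}\Big\}.
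\]
Hence there is $c_5>0$ such that for all $r>0$,
\[
|G(\rho,hx)|\le c_5\Big(\frac{Q(\rho,r)}\ep+\frac Mr\Big)\io\rho h.
\]
We choose $r:=e^{-c_6H_*}$ and $\ep:=c_7r$. Here $c_6$ is so large that $c_5Q(\rho(s),r)\le\frac14$ for $s\le t$, which is possible by \eqref{equi}. The constant $c_7\in(0,1]$ is so small that $c_5c_7M\le\frac14$ and
\[
\frac M{2\ep}\,e^{-1/(2\ep)}\le\kappa:=\frac{M^2}{8\pi}-M\qquad\text{for all }\ep\le c_7.
\]
Note that $\kappa>0$ because $M>8\pi$. Since $G(\rho,x)=-M^2/(4\pi)$, we obtain on $[0,t]$
\[
\io\rho\dv\xi+G(\rho,\xi)\le-2\kappa+\frac1\ep\io\rho h\Big(\frac12-g\Big)\le-2\kappa+\frac M{2\ep}\,e^{-1/(2\ep)}\le-\kappa.
\]
Now \eqref{mom} and \eqref{rate1} yield
\[
\kappa t\le C\sqrt{H_*}+\frac C\ep\Big(H_*^2+\sqrt{tH_*}\Big).
\]
Thus $t\le C\ep^{-2}H_*^2\le e^{CH_*}$, which proves (iii).
\end{proof}

\appendix
\section{Appendix}

It remains to solve the regularized problem used in Lemma \ref{lem:local}. This is done by the usual Galerkin method (cf.\ \cite{FNP}). We include the argument because the existence time must not depend on $\delta$.

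\begin{thm}\label{thm:galerkin}
For all $M>0$ and $j\in\mathbb N$ there are $\tau,K>0$ with the following property. For every $\delta\in(0,1]$ and all admissible data of mass $M$ with $N(\rho_0,m_0)\le j$, there is $(\rho,m,u)\in\cS_\delta(\tau,K)$ which attains these data and satisfies \eqref{energy} on $[0,\tau]$.
\end{thm}

\begin{proof}
We first approximate the data. Let $\rho_{0,n}:=(1-\frac1n)\,\eta_{1/n}*\rho_0+b_n$ in $\Om$, where the constant $b_n>0$ is chosen so that the mass is $M$. Then $b_n\to0$ and $\rho_{0,n}\to\rho_0$ in the Orlicz space $L\log L(\Om)$. Put $w_0:=m_0/\sqrt{\rho_0}\in L^2(\Om;\R^2)$, with $w_0=0$ where $\rho_0=0$. Define $u_{0,n}\in X_n$ by
\[
\io\rho_{0,n}u_{0,n}\cdot\xi=\io\sqrt{\rho_{0,n}}\,w_0\cdot\xi\qquad\text{for all }\xi\in X_n,
\]
and let $m_{0,n}:=\rho_{0,n}u_{0,n}$. Then $\io\rho_{0,n}|u_{0,n}|^2\le\|w_0\|_2^2$, and $\io m_{0,n}\cdot\xi\to\io m_0\cdot\xi$ for all $\xi\in\bigcup_kX_k$. With Lemma \ref{lem:weak} we get
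\begin{equation}\label{data}
\limsup_{n\to\infty}E(\rho_{0,n},m_{0,n})\le E(\rho_0,m_0).
\end{equation}
For large $n$ we thus have $H(\rho_{0,n})\le j+1$ and
\[
E(\rho_{0,n},m_{0,n})\le E_*:=j+1+\frac{M^2}{4\pi}\log^+\diam\Om.
\]
By \eqref{equi}, there is $r\in(0,\frac12]$, depending only on $j$, such that $Q(\rho_{0,n},2r)\le1$ for these $n$.

Fix such an $n$. A velocity $u\in C([0,t_*];X_n)$ is smooth in $x$ and compactly supported in $\Om$, so its flow leaves $\Om$ invariant. The method of characteristics gives a positive classical solution $\rho[u]$ of the continuity equation with initial value $\rho_{0,n}$. On bounded sets, the map $u\mapsto\rho[u]$ is Lipschitz for the supremum norms, with a constant of order $t_*$.

The bilinear form $(v,\xi)\mapsto\io\rho[u]\,v\cdot\xi$ is positive definite on $X_n$. Hence \eqref{mom} for $\xi\in X_n$, with $\rho=\rho[u]$, $m=\rho u$ and $m(0)=m_{0,n}$, is a fixed point equation for $u$. For small $t_*$ the contraction principle gives a solution $(\rho_n,m_n,u_n)$, which is of class $C^1$ in time. The continuity equation implies
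\[
\frac d{dt}\io\rho_n\log\rho_n=-\io\rho_n\dv u_n,\qquad\frac d{dt}W(\rho_n)=G(\rho_n,u_n).
\]
Taking $\xi=u_n(t)$ in the differentiated form of \eqref{mom}, we therefore obtain
\begin{equation}\label{engal}
\frac d{dt}E(\rho_n,m_n)+a_\delta(u_n,u_n)=0.
\end{equation}

Now we apply Lemma \ref{lem:time} with $q=1$ and $s=0$, and put $\tau:=c_3r/\sqrt{\log(1/r)}$. Together with \eqref{engal}, the lemma shows that $N$ and $\int_0^ta_\delta(u_n,u_n)$ are bounded by a constant $K$, as long as the solution exists and $t\le\tau$. Neither $\tau$ nor $K$ depends on $n$ or $\delta$.

All norms on $X_n$ are equivalent, so $\int_0^t\|u_n\|_{C^2}$ stays bounded. Hence $\rho_n$, $1/\rho_n$ and $\nabla\rho_n$ stay bounded, and then the bound on $N$ keeps $u_n$ bounded in $X_n$. The solution thus exists on all of $[0,\tau]$.

Finally we let $n\to\infty$ with $\delta$ fixed. Condition \eqref{noconc} holds because $\|u_n-\eta_\ep*u_n\|_\infty\le C\ep^{3/4}\|D^2u_n\|_2$. Lemma \ref{lem:limit} gives a limit in $\cS_\delta(\tau,K)$, which attains the data $(\rho_0,m_0)$. The inequality \eqref{energy} follows from \eqref{lsc}, \eqref{data} and \eqref{engal}.
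\end{proof}

\begin{thebibliography}{99}

\bibitem{AMZ} P.~Antonelli, P.~Marcati and H.~Zheng. An intrinsically hydrodynamic approach to multidimensional QHD systems. arXiv:1912.05448.

\bibitem{BHN} P.~Biler, W.~Hebisch and T.~Nadzieja. The Debye system: existence and large time behavior of solutions. \emph{Nonlinear Anal.} 23 (1994), 1189--1209.

\bibitem{BDP} A.~Blanchet, J.~Dolbeault and B.~Perthame. Two-dimensional Keller--Segel model: optimal critical mass and qualitative properties of the solutions. \emph{Electron. J. Differential Equations} 2006, No.~44.

\bibitem{Cao} X.~Cao. An interpolation inequality and its application in the Keller--Segel model. arXiv:1707.09235.

\bibitem{CL} E.~Carlen and M.~Loss. Competing symmetries, the logarithmic HLS inequality and Onofri's inequality on $S^n$. \emph{Geom. Funct. Anal.} 2 (1992), 90--104.

\bibitem{Chae} D.~Chae. On the nonexistence of global weak solutions to the Navier--Stokes--Poisson equations in $\R^N$. arXiv:0902.1153.

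\bibitem{CHL} L.~Chen, F.~Huang and L.~Liu. Weak entropy solution for a Keller--Segel type fluid model. arXiv:2108.04721.

\bibitem{CLO} W.~Chen, C.~Li and B.~Ou. Classification of solutions for an integral equation. \emph{Comm. Pure Appl. Math.} 59 (2006), 330--343.

\bibitem{CGT} J.~Colliander, M.~Grillakis and N.~Tzirakis. Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations. \emph{Comm. Pure Appl. Math.} 62 (2009), 920--968.

\bibitem{DFPS} B.~Ducomet, E.~Feireisl, H.~Petzeltov\'a and I.~Stra\v skraba. Global in time weak solutions for compressible barotropic self-gravitating fluids. \emph{Discrete Contin. Dyn. Syst.} 11 (2004), 113--130.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y and H.~Petzeltov\'a. On the existence of globally defined weak solutions to the Navier--Stokes equations. \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

\bibitem{IM} S.~Inutsuka and S.~M.~Miyama. Self-similar solutions and the stability of collapsing isothermal filaments. \emph{Astrophys. J.} 388 (1992), 392--399.

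\bibitem{Lions} P.-L.~Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}. Oxford University Press, 1998.

\bibitem{Moini} N.~Moini. Kinetic interaction Morawetz and concentration estimates. arXiv:2109.05004.

\bibitem{Ost} J.~Ostriker. The equilibrium of polytropic and isothermal cylinders. \emph{Astrophys. J.} 140 (1964), 1056--1066.

\bibitem{PV} F.~Planchon and L.~Vega. Bilinear virial identities and applications. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 261--290.

\bibitem{PW} P.~I.~Plotnikov and W.~Weigant. Isothermal Navier--Stokes equations and Radon transform. \emph{SIAM J. Math. Anal.} 47 (2015), 626--653.

\bibitem{SS} T.~Senba and T.~Suzuki. Weak solutions to a parabolic-elliptic system of chemotaxis. \emph{J. Funct. Anal.} 191 (2002), 17--51.

\bibitem{Sto} J.~S.~Stod\'o\l kiewicz. On the gravitational instability of some magneto-hydrodynamical systems of astrophysical interest, Part III. \emph{Acta Astron.} 13 (1963), 30--54.

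\bibitem{Yu} C.~Yu. Endpoint compactness and finite-energy weak solutions for the 2D isothermal compressible Navier--Stokes. arXiv:2610.12387.

\bibitem{ZT} Y.~Zhang and Z.~Tan. On the existence of solutions to the Navier--Stokes--Poisson equations of a two-dimensional compressible flow. \emph{Math. Methods Appl. Sci.} 30 (2007), 305--329.

\end{thebibliography}

\end{document}
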